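# The dimensions of singular modular forms and singular automorphic products on O(n,2)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the dimensions in which the singular weight $n/2-1$ is attained on $\mathrm O(n,2)$, allowing all lattices, levels and multiplier systems. Nonzero singular modular forms exist if and only if $n$ is even or $n\in\{3,5\}$. Holomorphic Borcherds products of singular weight exist if and only if $n\in\{3,4,5,6,8,10,12,14,18,26\}$. This settles a conjecture of Sun, Wang and Williams: it holds for every $n\ne5$ and fails for $n=5$, where we construct products of weight $3/2$. In even dimension we show that the discriminant restricts which cusp forms occur as boundary values of singular forms.

## 1. Introduction

Let $V$ be a rational quadratic space of signature $(n,2)$ with $n\ge3$. Throughout,
$$k=n/2-1 .$$
A non-constant holomorphic modular form for an arithmetic subgroup of $\mathrm O^+(V)$ has weight at least $k$. A *singular form* is a holomorphic modular form of weight $k$ for some such subgroup, with some multiplier system of finite order. Following [WW], a nonzero form is *special* if its zero set is a union of rational quadratic divisors $v^\perp$. Every holomorphic Borcherds product is special.

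Singular Borcherds products include the denominator function $\Phi_{12}$ of the fake monster algebra. In 1995 Borcherds asked whether there are finitely many, and whether any exist beyond $n=26$ [Bo1, §17].

### Previous results

Classifications under restrictions on the lattice were obtained by Scheithauer and others; see [Sch, DSW]. The strongest known results are these.

* Wang and Williams [WW] proved that a special singular form has $n\le20$ or $n=26$. Their proof uses Wang's classification of reflective lattices of large rank.
* Li and Wang [LW] proved that there are finitely many singular products up to conjugation.
* Sun, Wang and Williams [SWW] classified the singular products on lattices $2U\oplus K$, where $U$ is the unimodular hyperbolic plane. These occur exactly for $n\in\{3,4,6,8,10,12,14,18,26\}$. They conjectured that the same list holds for arbitrary even lattices [SWW, §1.3]. This expectation also appears in [WW].

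The dimensions $5,7,9,11,13,15,16,17,19,20$ remained open.

For singular forms that need not be products, Müller and Scheithauer [MS] described the whole space for even unimodular lattices in terms of elliptic modular forms, assuming the weighted fundamental lemma. Kiefer [Ki] studied singular forms with Eisenstein boundary values. I know of no earlier result excluding singular forms in any dimension.

### New results

**Theorem 1.** *For $n\ge3$ the following are equivalent.*

1. *Some even lattice of signature $(n,2)$ carries a holomorphic Borcherds product of singular weight.*
2. *There is a special singular form in signature $(n,2)$.*
3. $n\in\{3,4,5,6,8,10,12,14,18,26\}$.

*For $n=5$ one can take the lattice $U(2)\oplus U(2)\oplus\langle4\rangle^{\oplus3}$.*

**Theorem 2.** *For $n\ge 3$, a nonzero singular form exists on some space of signature $(n,2)$ if and only if $n$ is even or $n\in\{3,5\}$.*

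Thus for odd $n\ge7$ the singular weight is never attained, at any level. By contrast, theta series attain every singular weight of Siegel modular forms.

The singular Eisenstein series of [MS] restrict to elliptic cusp forms on one-dimensional cusps. Our third result shows that this requires trivial discriminant or complex multiplication.

**Theorem 3.** *Let $n\ge6$ be even and suppose $E=\mathbb Q\big(\sqrt{(-1)^k\det V}\big)\neq\mathbb Q$. Let $f$ be the value of a singular form at a one-dimensional cusp.*

1. *If $k$ is even, the cuspidal part of $f$ is zero. Hence singular forms on $V$ are determined by their values at the zero-dimensional cusps.*
2. *If $k$ is odd, every newform contributing to the cuspidal part of $f$ has complex multiplication by $E$.*

The non-existence proofs all study the boundary form $f$. In odd dimension its coefficients lie in finitely many square classes (§3). For a special form, $f$ has no zeros in the upper half-plane and has order at most one at each cusp of its own symmetry group (§4). We use neither the classification of reflective lattices nor the trace formula. We do not classify the individual products in the dimensions where they exist.

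### Results used

Besides standard facts about modular forms, we use the following.

**(K)** (Kneser [Kn]) For $n\ge6$, every arithmetic subgroup of $\mathrm{Spin}(V)$ is a congruence subgroup.

**(V)** (Vignéras [Vi]; see also [Br]) Let $g\ne0$ be a modular form of half-integral weight on $\Gamma_0(N)$ with a Dirichlet character. If its nonzero coefficients of positive index lie in finitely many square classes, its weight is $1/2$ or $3/2$.

**(B)** (Borcherds [Bo2, Theorem 13.3]) Let $L$ be an even lattice of signature $(n,2)$ with quadratic form $Q$. Let $\sum c(\gamma,m)q^m\mathfrak e_\gamma$ be a weakly holomorphic form of weight $-k$ for its Weil representation, with $c(\gamma,m)\in\mathbb Z$ for $m\le0$. Its Borcherds product has weight $c(0,0)/2$ and divisor supported on rational quadratic divisors. For primitive $v\in L'$ with $Q(v)>0$, the order along $v^\perp$ is $\sum_{j\ge1}c(jv,-j^2Q(v))$.

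Section 6 also uses Deligne's bound and the spectrum of dual polar graphs.

## 2. Fourier expansions

Write $Q(v)=(v,v)/2$ and $\mathbf e(x)=e^{2\pi ix}$. Assume $n\ge5$. By Meyer's theorem,
$$V=(\mathbb Qe\oplus\mathbb Qe')\perp V_1,\qquad V_1=\mathbb Q\oplus W\oplus\mathbb Q,\qquad Q(\tau,z,\omega)=Q(z)-\tau\omega .$$
Here $e,e'$ are isotropic with $(e,e')=1$, and $W$ is positive definite of dimension $2k$. On $V_1$ put $\langle\,,\rangle=-(\,,)$.

Let $C\subset V_1(\mathbb R)$ be the cone $Q<0,\ \tau>0$. The tube domain $\mathcal H=V_1(\mathbb R)+iC$ embeds in $V(\mathbb C)$ by
$$\tilde Z=e'+Z-Q(Z)e,\qquad (\tilde Z,\overline{\tilde Z})=4Q(\operatorname{Im}Z).$$
For a rational isometry $g\in\mathrm O^+(V)$ write $g\tilde Z=j(g,Z)\widetilde{gZ}$ and $F|g=j(g,Z)^{-k}F(gZ)$. For odd $n$ this is defined up to sign. If $F$ is singular or special, so is $F|g$.

Let $[a,x,b]\in V_1$ be the vector with $\langle[a,x,b],Z\rangle=a\tau+(x,z)+b\omega$. Then $Q([a,x,b])=Q(x)-ab$. A singular form has an expansion
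$$F(Z)=\sum_{\lambda\in\Sigma}c(\lambda)\,\mathbf e(\langle\lambda,Z\rangle).$$
Its support $\Sigma$ lies in a lattice in $V_1$ and consists of isotropic vectors in $\overline C$ [Bo1, §3; WW, §2]. That is, $a,b\ge0$ and $ab=Q(x)$.

For $\xi\in W$ define the Eichler transformations
$$\begin{aligned}P_\xi[a,x,b]&=[a+(x,\xi)+bQ(\xi),\ x+b\xi,\ b],\\ P'_\xi[a,x,b]&=[a,\ x+a\xi,\ b+(x,\xi)+aQ(\xi)].\end{aligned}$$
The form $F$ is invariant under these for $\xi$ in some lattice in $W$.

**The boundary form.** Put
$$f(\omega)=\lim_{\tau\to i\infty}F(\tau,z,\omega)=\sum_{b\ge0}c(0,0,b)\,\mathbf e(b\omega).$$
An element $\gamma\in\mathrm{SL}_2(\mathbb Q)$ with bottom row $(c,d)$ defines $\gamma^*\in \mathrm O^+(V)$ by
$$\gamma^*(\tau,z,\omega)=\Big(\tau-\frac{cQ(z)}{c\omega+d},\ \frac z{c\omega+d},\ \gamma\omega\Big),\qquad j(\gamma^*,Z)=c\omega+d .$$
The boundary form of $F|\gamma^*$ is $f|_k\gamma$. So $f$ is a holomorphic modular form of weight $k$, with multiplier, for a finite-index subgroup of $\mathrm{SL}_2(\mathbb Z)$.

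If $F\ne0$, then $F$ is non-constant and $\Sigma$ contains a nonzero isotropic vector. We may split $V_1$ so that this vector is $[0,0,b]$. Hence *we can always choose coordinates in which $f\neq0$.*

**A local condition.** For $b>0$ put $\varphi_b(x)=c(Q(x)/b,x,b)$. This function on $W$ is supported on a lattice and, by invariance under the $P_\xi$, periodic under a lattice. It therefore extends to a Schwartz function on $W(\mathbb A_f)$. The coefficient of $\mathbf e(b\omega)$ in $F$ is the theta series
$$\sum_{x\in W}\varphi_b(x)\,\mathbf e\big(Q(x)\tau/b+(x,z)\big).\tag{1}$$
Let $\iota(\tau,z,\omega)=(-1/\tau,\ z/\tau,\ \omega-Q(z)/\tau)$. By Poisson summation, passing from $F$ to $F|\iota$ replaces $\varphi_b$ by a nonzero multiple of its Fourier transform for the pairing $(x,y)/b$.

Let $p$ be an odd prime and $D\subset W_p$ a self-dual lattice. Call $F$ *good at $D$* if the supports of $F$ and $F|\iota$ lie in $\{[a,x,b]:a,b\in\mathbb Z_p,\ x\in D\}$. For a fixed lattice $K\subset W$, the form $F$ is good at $K_p$ for almost all $p$.

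**Lemma 4.** *Let $F$ be good at $D$, and let $b>0$ be $p$-integral. The restriction $\varphi$ of $\varphi_b$ to $W_p$ is a function on $D/bD$. Both $\varphi$ and*
$$\hat\varphi(y)=|D/bD|^{-1/2}\sum_{x\in D/bD}\varphi(x)\,\mathbf e\big((x,y)/b\big)$$
*are supported on the zeros of $Q/b:D/bD\to\mathbb Q_p/\mathbb Z_p$.*

*Proof.* By goodness, $\varphi_b$ and its adelic Fourier transform vanish unless the $p$-component lies in $\{x\in D:Q(x)\in b\mathbb Z_p\}$. The $p$-adic Fourier transform of $\varphi$ is obtained from the adelic one by integrating over the other components. So it satisfies the same support condition. In particular it is supported on $D$, which means that $\varphi$ is $bD$-periodic. ∎

This extends to arbitrary level and index the Weil invariance that is used at prime index in [MS].

## 3. Odd dimension: proof of Theorem 2

**Proposition 5.** *Let $n\ge5$ be odd. The nonzero coefficients of positive index of any boundary form $f$ lie in finitely many square classes.*

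*Proof.* Suppose $F$ is good at $D\subset W_p$ and $v_p(b)$ is positive and odd. For $t\in\mathbb Z_p^\times$ let
$$g(t)=\sum_{y\in D/bD}\mathbf e(tQ(y)/b).$$
Diagonalizing $Q$ writes $g(t)$ as a product of $2k$ quadratic Gauss sums modulo an odd power of $p$. Since $2k$ is odd, $g(t)=\left(\frac tp\right)g(1)$.

Use the support condition on $\hat\varphi$, complete the square, and then use the support condition on $\varphi$:
$$\begin{aligned}|D/bD|\,\varphi(0)&=|D/bD|^{1/2}\sum_y\hat\varphi(y)\,\mathbf e(tQ(y)/b)\\&=g(t)\sum_x\varphi(x)\,\mathbf e(-t^{-1}Q(x)/b)=g(t)\sum_x\varphi(x).\end{aligned}$$
Comparing $t=1$ with a non-residue gives $c(0,0,b)=\varphi(0)=0$.

So there is a finite set of primes outside which $v_p(b)$ is even whenever $b>0$ and $c(0,0,b)\ne0$. ∎

**Non-existence.** Let $n\ge7$ be odd and suppose $F\ne0$. Choose coordinates with $f\neq0$. The map $\gamma\mapsto\gamma^*$ lifts to $\mathrm{Spin}(V)$. By (K), $F$ therefore transforms with a multiplier under $\gamma^*$ for all $\gamma$ in some principal congruence subgroup.

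We identify this multiplier. Applying some $P_\xi$ to a nonzero $[0,0,b]\in\Sigma$ shows that the coefficient of $\mathbf e(a\tau)$ in $F$ is nonzero for some $a>0$. As in (1), this coefficient is a theta series of rank $2k$, now in the variables $(\omega,z)$. It transforms with the same multiplier as $F$. So on $\Gamma(N)$, for $N$ sufficiently divisible, the multiplier is the standard theta multiplier of weight $k$. Thus $f(N\omega)\in M_k(\Gamma_1(N^2))$.

The character components of $f(N\omega)$ are linear combinations of forms $(f|_k\gamma)(N\omega)$ with $\gamma\in\mathrm{SL}_2(\mathbb Z)$. Proposition 5 applies to each $f|_k\gamma$. Applying (V) to a nonzero component gives $k\le3/2$, a contradiction.

**Existence.** For $n=3,4,6,8$ there are singular products [SWW], and $n=5$ is treated in §5.

For an integer $k\ge4$, choose $0\le a\le2k$ with $a+k\equiv0\pmod{12}$. Let $\vartheta$ be the odd Jacobi theta function and $\vartheta_{3/2}(\tau,z)=\eta(\tau)\vartheta(\tau,2z)/\vartheta(\tau,z)$ the quintuple product. They have the multipliers of $\eta^3$ and $\eta$. Hence
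$$\prod_{i\le a}\vartheta(\tau,2z_i)\prod_{a<i\le2k}\vartheta_{3/2}(\tau,2z_i)$$
is a holomorphic Jacobi form of weight $k$ and trivial character for an even lattice of rank $2k$. It is the first Fourier–Jacobi coefficient of its Gritsenko lift (see [CG]), which is therefore a nonzero singular form. ∎

## 4. The weight of a special singular form

**Theorem 6.** *If a special singular form exists, then $k\le6$ or $k\in\{8,12\}$.*

We may assume $n\ge5$. Let $F$ be special and singular, and fix a lattice in $V$ preserved by its modular group. A *mirror* is a divisor $v^\perp$ on which $F$ vanishes; we take $v$ primitive in this lattice. The divisor of $F$ is algebraic on the Baily–Borel compactification, so the mirrors form finitely many orbits. In particular $(v,v)$ is bounded.

**Lemma 7.** *Let $Z_m$ lie on a mirror $v_m^\perp$, with $|Q(\operatorname{Im}Z_m)|\to\infty$. Let $u\in V$ be isotropic with $(u,\tilde Z_m)$ bounded. Then $(v_m,u)=0$ for large $m$.*

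*Proof.* Write $u=u_++u_-$, where $u_-$ is the projection to the negative plane spanned by $\operatorname{Re}\tilde Z_m$ and $\operatorname{Im}\tilde Z_m$. Then
$$(u_+,u_+)=-(u_-,u_-)=\frac{|(u,\tilde Z_m)|^2}{2|Q(\operatorname{Im}Z_m)|}\longrightarrow0 .$$
The vector $v_m$ lies in the positive definite complement of this plane. So $(v_m,u)^2\le(v_m,v_m)(u_+,u_+)\to0$. The rational numbers $(v_m,u)$ have bounded denominators, and the claim follows. ∎

The lemma always applies to $u=e$. So for large $m$ we have $v_m=\alpha_me+\mu_m$ with $\mu_m\in V_1$. The mirror is then the affine hyperplane
$$\langle\mu_m,Z\rangle=\alpha_m,\tag{2}$$
where $(\alpha_m,\mu_m)$ lies in a fixed lattice and $Q(\mu_m)$ is positive and bounded.

**Lemma 8.** *If $f\ne0$, then $f$ has no zeros in the upper half-plane.*

*Proof.* Suppose $f(\omega_0)=0$. By Hurwitz's theorem, $F$ has zeros $(im,0,\omega_m)$ with $m\to\infty$ and $\omega_m\to\omega_0$. Apply Lemma 7 to $e$ and to $[0,0,1]$. We obtain a mirror (2) with $\mu=[0,x,b]$, and $x\ne0$ because $Q(\mu)>0$.

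Its equation $(x,z)+b\omega=\alpha$ does not involve $\tau$, and can be solved for $z$ for every $\omega$. Letting $\tau\to i\infty$ along the mirror gives $f=0$, a contradiction. ∎

**Lemma 9** ([WW, Theorem 2.1]). *If $\sigma$ is the reflection in a mirror of the form (2), then $F\circ\sigma=-F$.*

*Proof.* Since $\Sigma$ is isotropic, the wave operator of $V_1$ annihilates $F$, and hence $F+F\circ\sigma$. This sum is even in the normal coordinate and vanishes on the mirror. If it were nonzero, it would vanish there to some exact order $d\ge2$. Its image under the wave operator would then have exact order $d-2$, which is impossible. ∎

The next statement is the key step.

**Proposition 10.** *Suppose that $f\neq0$ has smallest exponent $h>0$. Then every exponent of $f$ is an integer multiple of $h$.*

*Proof.* Put $\rho=[0,0,h]\in\Sigma$. Note that $0\notin\Sigma$. The set $\Sigma$ contains vectors off the ray of $\rho$, such as $P_\xi\rho$. Among these choose $\lambda$ minimizing the positive number $\langle\rho,\lambda\rangle$. Put
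$$Y=\rho+\lambda\in C,\qquad r=\lambda-\rho .$$

*Step 1: two terms dominate in the direction $Y$.* If $\nu\in\Sigma$ is off the ray of $\rho$, then
$$\langle\nu,Y\rangle=\langle\nu,\rho\rangle+\langle\nu,\lambda\rangle\ge\langle\lambda,\rho\rangle .$$
Equality forces $\nu$ to be proportional to $\lambda$, and then $\nu=\lambda$. If $\nu=t\rho\in\Sigma$, then $t\ge1$, so the same inequality holds, with equality only for $\nu=\rho$. By dominated convergence, as $m\to\infty$,
$$F(Z+imY)\,\mathbf e(-\langle\rho,Z+imY\rangle)\longrightarrow c(\rho)+c(\lambda)\,\mathbf e(\langle r,Z\rangle)\tag{3}$$
locally uniformly on $V_1(\mathbb C)$. The limit vanishes exactly on parallel hyperplanes $H_j:\langle r,Z\rangle=t_0+j$, for $j\in\mathbb Z$.

*Step 2: every $H_j$ is a mirror.* Fix $Z_0\in H_j$. Hurwitz's theorem on the line $Z_0+\mathbb Cr$ gives points $Z_m\to Z_0$ with $F(Z_m+imY)=0$. For large $m$ these zeros lie on mirrors of the form (2).

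Taking imaginary parts, $\mu_m$ is orthogonal to $Y+\operatorname{Im}Z_m/m$. These vectors converge to $Y\in C$, so $Q$ is uniformly positive definite on their orthogonal complements. Thus the $\mu_m$ are bounded, and along a subsequence $\mu_m=\mu$ is constant. It follows that $\langle\mu,Y\rangle=0$. Then $\alpha_m=\langle\mu,Z_m\rangle$ converges in a discrete set, so it is eventually constant.

We obtain a mirror $H$ through $Z_0$ that is stable under translation by $iY$. By (3), the limit function vanishes on $H$. Hence $H=H_j$.

*Step 3: periodicity.* By Lemma 9, $F$ is invariant under the product of the reflections in $H_0$ and $H_1$. This product is translation by $r^\vee=2r/\langle r,r\rangle$. So $\langle\nu,r^\vee\rangle\in\mathbb Z$ for all $\nu\in\Sigma$.

Since $\rho$ and $\rho+r$ are isotropic, $\langle\rho,r^\vee\rangle=-1$. Therefore $t\rho\in\Sigma$ implies $t\in\mathbb Z$. ∎

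*Proof of Theorem 6.* Choose coordinates with $f\ne0$, and let
$$\Delta=\{\gamma\in\mathrm{SL}_2(\mathbb Q):f|_k\gamma\in\mathbb C^\times f\}.$$
This group contains $-1$ and a finite-index subgroup of $\mathrm{SL}_2(\mathbb Z)$. By Zariski density, the Lie algebra of its closure in $\mathrm{SL}_2(\mathbb R)$ is an ideal. The closure is not the whole group: an eigenfunction of all translations and dilations is constant, whereas $k>0$. So $\Delta$ is discrete.

It follows that $\Delta$ is commensurable with $\mathrm{SL}_2(\mathbb Z)$ and preserves a lattice in $\mathbb Q^2$. Replacing $f$ by $f|_kg$ for some $g\in\mathrm{GL}_2^+(\mathbb Q)$, we may assume $\Delta\subset\mathrm{SL}_2(\mathbb Z)$.

Proposition 10 applies to every $F|\gamma^*$, and its conclusion is unaffected by rescaling $\omega$. So the conclusion holds for every $\mathrm{GL}_2^+(\mathbb Q)$-translate of $f$.

Let $\Delta$ have index $d$ and $c$ cusps, of widths $w_i$. Let $h_i\ge0$ be the smallest exponent of $f|_k\gamma_i$, where $\gamma_i\in\mathrm{SL}_2(\mathbb Z)$ sends $\infty$ to the $i$-th cusp. If $h_i>0$, then $f|_k\gamma_i$ is invariant under $\omega\mapsto\omega+1/h_i$. By the definition of $\Delta$, this gives $1/h_i\in w_i\mathbb Z$. Lemma 8 and the valence formula now yield
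$$\frac{kd}{12}=\sum_{i=1}^cw_ih_i,\qquad w_ih_i\in\Big\{0,1,\frac12,\frac13,\dots\Big\}.\tag{4}$$

Suppose $k>6$. Then $c>d/2$ by (4), while the genus formula gives $c\le2+d/6$. Hence $d<6$, so $c\le2$, and so $d\le3$. The subgroup of index two has only one cusp. Two cases remain.

* If $(d,c)=(1,1)$, then $k=12w_1h_1>6$ forces $k=12$.
* If $(d,c)=(3,2)$, then $k=4(w_1h_1+w_2h_2)>6$ forces $k=8$. ∎

## 5. A singular product in signature (5,2)

Let $L=U(2)\oplus U(2)\oplus\langle4\rangle^{\oplus3}$. We use the coordinates
$$L'=\{(a,b,y)\in\mathbb Z^2\times\mathbb Z^2\times\mathbb Z^3\},\qquad Q=\frac{a\cdot b}2+\frac{|y|^2}8 .$$
Then $A=L'/L=\mathbb F_2^2\times\mathbb F_2^2\times(\mathbb Z/4)^3$. Put
$$R=\{\gamma\in A:Q(\gamma)\equiv\tfrac18 \bmod 1\},\qquad \delta=(0,0,(2,2,2)).$$

**Theorem 11.** *The lattice $L$ carries a holomorphic Borcherds product of weight $3/2$.*

We construct an input of weight $-3/2$ for the Weil representation $\varrho$ on $\mathbb C[A]$. Here $\varrho(T)\mathfrak e_\gamma=\mathbf e(-Q(\gamma))\mathfrak e_\gamma$, and $\varrho(S)$ is a scalar multiple of the finite Fourier transform. For $M\in \mathrm{Mp}_2(\mathbb Z)$ with bottom row $(c,d)$ write
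$$g|M=\sqrt{c\tau+d}^{\,3}\,\varrho(M)^{-1}g(M\tau).$$
With $q=\mathbf e(\tau)$, let
$$\vartheta_2=\sum_{m\text{ odd}}q^{m^2/8},\qquad \vartheta_3=\sum_m q^{m^2/2},\qquad \vartheta_4=\sum_m(-1)^mq^{m^2/2},$$
so that $\vartheta_2\vartheta_3\vartheta_4=2\eta^3$.

For $w\in\mathbb C[A]$ define
$$\Theta(w)=\sum_{b\in\mathbb F_2^2}\ \sum_{y\in\mathbb Z^3}w(0,b,y)\,q^{|y|^2/8},\qquad [w]=\frac{w}{\Theta(w)}\quad\text{if }\Theta(w)\neq0 .$$
The indicator of $\{a=0\}$ is an invariant vector for $U(2)\oplus U(2)$. So the theta transformation formula reads $\Theta(w)(M\tau)=\sqrt{c\tau+d}^{\,3}\,\Theta(\varrho(M)^{-1}w)(\tau)$. Hence
$$[w]\,|\,M=[\varrho(M)^{-1}w].\tag{5}$$
Since $[w]$ depends only on the line $\mathbb Cw$, we need to compute $\varrho$ only up to scalars.

**Lemma 12.** *There is an input $\eta^{-3}w$, where $w$ takes values $\pm1$ on $R$ and vanishes elsewhere.*

*Proof.* In $\mathbb C[\mathbb Z/4]$ put $v_2=\mathfrak e_1+\mathfrak e_3$, $v_3=\mathfrak e_0+\mathfrak e_2$ and $v_4=\mathfrak e_0-\mathfrak e_2$. Up to scalars, $T$ fixes $v_2$ and exchanges $v_3,v_4$, while $S$ fixes $v_3$ and exchanges $v_2,v_4$. Therefore
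$$w_0=\mathbf 1_{a=0}\otimes\frac12\sum_{\{i,j,l\}=\{2,3,4\}}v_i\otimes v_j\otimes v_l$$
spans a $\varrho$-stable line. We have $\Theta(w_0)=12\vartheta_2\vartheta_3\vartheta_4=24\eta^3$. By (5), $\eta^{-3}w_0$ is an input.

Up to permutation of the coordinates of $y$, the vector $w_0$ equals $1$ at $(0,b,(\pm1,0,0))$, equals $-1$ at $(0,b,(\pm1,2,2))$, and vanishes elsewhere. So its support is exactly $R\cap\{a=0\}$.

Let $u_1,u_2,u_3$ be the nonzero vectors of $\mathbb F_2^2$. Let $\mu$ run over the four $2\times3$ matrices
$$0,\qquad(u_1,u_2,u_3),\qquad(u_2,u_3,u_1),\qquad(u_3,u_1,u_2).$$
Consider the involution
$$\sigma_\mu(a,b,y)=(a+\mu y,\ b,\ y+2\mu^{\mathsf T}b)$$
of $A$. It changes $Q$ by $|\mu^{\mathsf T}b|^2/2$ modulo $1$. This is zero because the columns of $\mu$ sum to zero. So $\sigma_\mu$ is an isometry, and $\eta^{-3}\,w_0\circ\sigma_\mu$ is an input with support $R\cap\{a=\mu y\}$.

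For $(a,b,y)\in R$ we have $|y|^2\equiv1\pmod4$, so exactly one coordinate of $y$ is odd. As $\mu$ varies, $\mu y$ therefore runs once through $\mathbb F_2^2$. The four supports thus partition $R$, and we take $w=\sum_\mu w_0\circ\sigma_\mu$. ∎

**Lemma 13.** *There is an input*
$$G=q^{-1/8}\sum_{\gamma\in R}\mathfrak e_\gamma-2q^{-1/2}\mathfrak e_\delta+\sum_{\gamma\in A} c_\gamma\mathfrak e_\gamma+O(q^{1/8})$$
*with all $c_\gamma\in2\mathbb Z$ and $c_0=6$.*

*Proof.* Put
$$s(\tau)=\vartheta_3(2\tau)^2/\vartheta_4(2\tau)^2=1+8q+\cdots.$$
The function $\vartheta_3^2/\vartheta_4^2$ transforms under $\Gamma(2)$ by the character $(-1)^{c/2}$. Hence $s(M\tau)=(-1)^{c/4}s(\tau)$ for $M\in\Gamma_0(4)$. Moreover,
$$s(-1/\tau)=\frac{\vartheta_3(\tau/2)^2}{\vartheta_2(\tau/2)^2}=\frac14q^{-1/8}+O(q^{1/8}),\qquad s(\tau+\tfrac12)=\frac1{s(\tau)}.$$
In particular $s$ vanishes at the cusps $\pm1/2$.

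Since $L$ has level $8$, the group $\Gamma_0(8)$ preserves $\mathbb C\mathfrak e_0$. Also $\Theta(\mathfrak e_0)=\vartheta_3(4\tau)^3$ has no zeros in the upper half-plane. So
$$G=\sum_{M\in\Gamma_0(8)\backslash\mathrm{SL}_2(\mathbb Z)}\big(2(1+s)[\mathfrak e_0]\big)\,\big|\,M$$
is weakly holomorphic of weight $-3/2$ for $\varrho$.

Take the twelve representatives $N_c=\left(\begin{smallmatrix}1&0\\c&1\end{smallmatrix}\right)=ST^{-c}S^{-1}$ for $c=0,\pm2,4$, and $ST^j$ for $0\le j<8$. For even $c$, the matrix $N_c$ acts trivially on the factor $U(2)\oplus U(2)$. On each factor $\mathbb Z/4$, its inverse sends $\mathfrak e_0$ to a multiple of the Fourier transform of $y\mapsto\mathbf e(-cy^2/8)$. By (5), the contributions modulo $O(q^{1/8})$ are as follows.

* For $N_0$ we get $4\mathfrak e_0$.

* For $N_4$ the line is $\mathbb C\mathfrak e_\delta$, and $\Theta(\mathfrak e_\delta)=8q^{3/2}(1+O(q))$. We get $2(1-s)[\mathfrak e_\delta]\equiv-2q^{-1/2}\mathfrak e_\delta$.

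* For $N_{\pm2}$ the two lines are spanned by $(\mathfrak e_0\pm i\mathfrak e_2)^{\otimes3}$, placed at $a=b=0$. Their theta series have constant term $1$, and $s$ tends to $0$. Together they give $4\mathfrak e_0-4\sum_y\mathfrak e_{(0,0,y)}$, where $y$ runs over the three permutations of $(0,2,2)$.

* For $S$ the line is spanned by $\mathbf 1_A$, and $\Theta(\mathbf 1_A)=4(1+6q^{1/8}+\cdots)$. We get
$$\frac{\frac12q^{-1/8}+2+\cdots}{4(1+6q^{1/8}+\cdots)}\,\mathbf 1_A\equiv\frac18\big(q^{-1/8}-2\big)\mathbf 1_A .$$
Summing over the eight $T^j$ gives $q^{-1/8}\sum_{\gamma\in R}\mathfrak e_\gamma-2\sum_{Q(\gamma)=0}\mathfrak e_\gamma$.

All constant terms are even, and $c_0=4+4-2=6$. ∎

*Proof of Theorem 11.* The form $\eta^{-3}w$ has no constant term. By the two lemmas, the input $\frac12(G+\eta^{-3}w)$ has integral constant terms, has $c(0,0)=3$, and has principal part
$$q^{-1/8}\sum_{w(\gamma)=1}\mathfrak e_\gamma\ -\ q^{-1/2}\mathfrak e_\delta .$$
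By (B), its Borcherds product has weight $3/2$. A pole could only come from a vector $v\in\delta+L$ with $Q(v)=1/2$.

Every $v\in\delta+L$ has the form $(2a,2b,2y)$ with all three coordinates of $y$ odd. Thus
$$Q(v)=2a\cdot b+\frac{|y|^2}2\equiv\frac32\pmod2 .$$
So the negative coefficient belongs to an empty divisor, and the product is holomorphic. ∎

*Proof of Theorem 1.* Statement 1 implies statement 2 by (B).

Assume statement 2. Theorem 6 gives $n\le14$ or $n\in\{18,26\}$. The non-existence part of Theorem 2 removes $n=7,9,11,13$. This proves statement 3.

Finally, statement 3 implies statement 1 by Theorem 11 for $n=5$, and by the known products listed in [SWW] for the other values. ∎

## 6. Even dimension: proof of Theorem 3

Now $k\ge2$ is an integer. Shrinking the group, we may assume that $F$ has trivial character. Choose the coordinates of §2 so that $f$ is the value at the given cusp. We derive a relation between Hecke operators and Kneser neighbours, an analogue at inert primes of the neighbour formula in [MS].

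**Step 1: a family of singular forms.** Let $\mathbf G=\mathrm{Spin}(V)$, and let $\mathrm{SO}^+(V)$ act on the space of all singular forms by $gF=F|g^{-1}$. By (K) and strong approximation, the action of $\mathbf G(\mathbb Q)$ extends to a smooth action of $\mathbf G(\mathbb A_f)$. This extension is compatible with conjugation by $\mathrm{SO}^+(V)$.

Fix an even lattice $L=2U\oplus K$ adapted to our coordinates. Then $F$ is fixed by the principal congruence subgroup $\mathcal K\subset\mathbf G(\hat{\mathbb Z})$ of some level $N$. Let $p\ge7$ be inert in $E$, with $p\nmid N\det K$. Write $\mathcal K^p$ for the part of $\mathcal K$ away from $p$.

For a self-dual lattice $D\subset W_p$ put $L_D=2U_p\oplus D$. For $\Lambda=gL_p$ with $g\in\mathbf G(\mathbb Q_p)$, the form $F_\Lambda=gF$ is well defined. Let $t\in\mathrm{SO}^+(V_1)$ be given by
$$t[a,x,b]=[pa,x,b/p].$$
Whenever $t^{-j}L_D\in\mathbf G(\mathbb Q_p)L_p$, define
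$$F_{D,j}=t^jF_{t^{-j}L_D}.$$
This form is fixed by $\mathcal K^p$ and by the stabilizer of $L_D$. Hence it is good at $D$, and its boundary form $f_{D,j}$ gives
$$g_{D,j}(\omega)=f_{D,j}(N\omega)\in M_k(\Gamma_1(N^2)).$$

The element $t^2$ lifts to $\mathbf G(\mathbb Q)$. So whether $F_{D,j}$ is defined depends only on $D$ and $j\bmod2$. Some power of this lift lies in $\mathcal K^p$ away from $p$. Therefore $F_{D,j+2m}=F_{D,j}$ for a fixed $m\ge1$.

**Step 2: the neighbour relation.** Let $v_p(b)=1$, and let $\varphi$ be the function on $D/pD$ attached to $F_{D,j}$ by Lemma 4. Let $X\subset D/pD$ be a maximal isotropic subspace. As $p$ is inert, $\dim X=k-1$ and $X^\perp/X$ is anisotropic. The support condition on $\varphi$ gives
$$\sum_X\hat\varphi=p^{-1}\sum_{X^\perp}\varphi=p^{-1}\sum_X\varphi .$$
The same holds with $\varphi$ and $\hat\varphi$ exchanged. Hence
$$\sum_{y\in X}\varphi(y)=0.\tag{6}$$

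We identify the terms. The value $\varphi(0)$ is the $b$-th coefficient of $f_{D,j}$.

Lift a nonzero vector of $X$ to an isotropic $y\in D$, and let $\ell\subset X$ be its line. Put $u=-py/b$, and choose an isotropic $u'\in D$ with $(u,u')=1$. The Kneser neighbour $D_\ell$ is obtained from $D$ by replacing $u,u'$ with $u/p,\,pu'$.

The value $\varphi(y)$ is the coefficient of $[0,0,b]$ in $P_{u/p}F_{D,j}$, where $P_{u/p}$ acts at $p$. This coefficient is unchanged by the elements $P'_\xi$. Both assertions follow from §2 by rational approximation.

The map $P'_{-pu'}P_{u/p}$ sends
$$[1,0,0],\quad[0,0,1],\quad[0,u,0],\quad[0,u',0]$$
respectively to
$$[1,-pu',0],\quad[0,u/p,0],\quad[0,u,-p],\quad[1/p,0,0],$$
and fixes their orthogonal complement. So it carries $L_D$ to $t^{-1}L_{D_\ell}$, and $F_{D,j}$ to $t^{-1}F_{D_\ell,j+1}$. In particular $F_{D_\ell,j+1}$ is defined, and $\varphi(y)$ is the $(b/p)$-th coefficient of $f_{D_\ell,j+1}$.

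By (6), the form $T_pg_{D,j}+(p-1)\sum_{\ell\subset X}g_{D_\ell,j+1}$ has zero coefficients at all indices prime to $p$. A form of positive weight and level prime to $p$ with this property vanishes. Thus
$$T_p\,g_{D,j}=-(p-1)\sum_{\ell\subset X}g_{D_\ell,j+1}.\tag{7}$$

**Step 3: a finite graph.** Fix a maximal isotropic $X_0\subset K/pK$, and let $D_0\subset K_p$ be the preimage of $X_0^\perp$. With the form $pQ$, the quotient $D_0'/D_0$ is a split quadratic space of dimension $2(k-1)$ over $\mathbb F_p$. The self-dual lattices $D$ between $D_0$ and $D_0'$ correspond to its maximal isotropic subspaces.

These are the vertices of the dual polar graph of type $\mathsf D_{k-1}(p)$, in which two subspaces are adjacent if they meet in codimension one. This graph is connected and bipartite. By [BCN, Theorem 9.4.3], its adjacency operator $\mathcal N$ has eigenvalues
$$\frac{p^{k-1-i}-p^i}{p-1},\qquad0\le i\le k-1 .$$
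For a vertex $D$ take $X=pD_0'/pD$. Then the lattices $D_\ell$ in (7) are exactly the vertices adjacent to $D$.

Let $\alpha$ be the $T_p$-eigenvalue of a cuspidal newform contributing to $g_{K_p,0}=f(N\omega)$. Let $\Pi$ be the spectral projection onto the $\alpha$-eigenspace of $T_p$. Put $\psi_j(D)=\Pi g_{D,j}$ if the distance from $K_p$ to $D$ is congruent to $j$ modulo $2$, and $\psi_j(D)=0$ otherwise. Then
$$\psi_0\ne0,\qquad\psi_{2m}=\psi_0,\qquad\alpha\psi_j=-(p-1)\mathcal N\psi_{j+1}.$$
So $\alpha^{2m}$ is an eigenvalue of $((p-1)\mathcal N)^{2m}$, and
$$|\alpha|=|p^{k-1-i}-p^i|\quad\text{for some }i .$$

If $2i\ne k-1$, then, since $p\geq7$,
$$|\alpha|\ge p^{k/2}(1-1/p)>2p^{(k-1)/2}.$$
This contradicts Deligne's bound. Hence $k$ is odd and $\alpha=0$. This holds for almost all primes inert in $E$, so the newform has complex multiplication by $E$.

For even $k$, no cuspidal newform can contribute, so every boundary form is an Eisenstein series. If $F$ also vanishes at all zero-dimensional cusps, then all its boundary forms vanish, and $F=0$ by §2. ∎

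## References

[Bo1] R. E. Borcherds, *Automorphic forms on $\mathrm O_{s+2,2}(\mathbb R)$ and infinite products*, Invent. Math. 120 (1995).

[Bo2] R. E. Borcherds, *Automorphic forms with singularities on Grassmannians*, Invent. Math. 132 (1998).

[BCN] A. E. Brouwer, A. M. Cohen, A. Neumaier, *Distance-regular graphs*, Springer, 1989.

[Br] J. H. Bruinier, *On a theorem of Vignéras*, Abh. Math. Sem. Univ. Hamburg 68 (1998).

[CG] F. Cléry, V. Gritsenko, *Modular forms of orthogonal type and Jacobi theta-series*, arXiv:1106.4733.

[DSW] T. Driscoll-Spittler, N. R. Scheithauer, J. Wilhelm, *Reflective modular varieties and their cusps*, arXiv:2312.02768.

[Ki] P. Kiefer, *Orthogonal Eisenstein series at harmonic points and modular forms of singular weight*, arXiv:2111.06245.

[Kn] M. Kneser, *Normalteiler ganzzahliger Spingruppen*, J. reine angew. Math. 311/312 (1979).

[LW] J. Li, H. Wang, *Finiteness of strongly reflective modular forms*, arXiv:2611.16819.

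[MS] M. K.-H. Müller, N. R. Scheithauer, *Eisenstein series for orthogonal groups and Kneser neighbours*, arXiv:2610.26697.

[Sch] N. R. Scheithauer, *Automorphic products of singular weight*, Compos. Math. 153 (2017).

[SWW] K. Sun, H. Wang, B. Williams, *Singular automorphic products and BKM algebras*, arXiv:2609.15658.

[Vi] M.-F. Vignéras, *Facteurs gamma et équations fonctionnelles*, in: Modular functions of one variable VI, Lecture Notes in Math. 627, Springer, 1977.

[WW] H. Wang, B. Williams, *On the non-existence of singular Borcherds products*, arXiv:2301.13367.
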